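\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A priori bounds for positive solutions to superlinear\\
elliptic equations in Lipschitz and H\"older domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider positive solutions to $-\Delta u=u^p$, $1<p<\frac{N+2}{N-2}$, with zero Dirichlet data
in a bounded domain whose boundary is locally the graph of a continuous function.
We prove that the a priori bound of Gidas and Spruck holds whenever the modulus of continuity
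of the boundary is $o(\sqrt r)$. This covers all Lipschitz domains and all domains of class
$C^\alpha$ with $\alpha>\frac12$. The condition is sharp: for $N\ge3$ and every $p$ the bound fails
in a domain of class $C^{1/2}$. We also show that the Dirichlet problem has no positive solutions
in any Lipschitz epigraph.
\end{abstract}

\section{Introduction}

This paper deals with a priori bounds for nonnegative solutions to the superlinear Dirichlet problem
\begin{equation}\label{*}
-\Delta u=f(u)\quad\mbox{in }\Omega,\qquad u\in H^1_0(\Omega).
\end{equation}
Here $\Omega\subset\R^N$ ($N\ge2$) is a bounded domain, and $f:[0,\infty)\to[0,\infty)$ is a continuous
function such that
\begin{equation}\label{f}
\lim_{s\to\infty}s^{-p}f(s)=1,\qquad p>1,\qquad (N-2)p<N+2.
\end{equation}
These restrictions on $p$ are in force throughout.
We say that \eqref{*} has an {\em a priori bound} if its nonnegative solutions form a bounded subset
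of $L^\infty(\Omega)$.

Such bounds are the basis of degree and continuation arguments for superlinear problems.
In smooth domains they were obtained by Brezis and Turner \cite{BT} for $p<\frac{N+1}{N-1}$.
Gidas and Spruck \cite{GS2} reached the whole subcritical range in domains of class $C^1$
by a blow--up argument, which rests on Liouville theorems in $\R^N$ \cite{GS1} and in a half--space.
The approach of de Figueiredo, Lions and Nussbaum \cite{FLN} uses moving planes and needs
convexity or smoothness. Some hypothesis on $\Omega$ is to be expected, because solutions can
concentrate in small chambers attached by narrow necks (cf.\ Dancer \cite{Dancer}).

Much less is known for nonsmooth boundaries.
In Lipschitz domains McKenna and Reichel \cite{MR} proved a priori bounds, even for very weak
solutions, when $p$ is below an exponent of Brezis--Turner type. That exponent tends to $1$ as the
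corners become sharper. Dai and Qin \cite{DQ} treated all subcritical $p$ under a condition which makes
the blow--up limits of the domain cones. To our knowledge it has remained open whether the
Gidas--Spruck bound holds in every Lipschitz domain, even for $f(u)=u^p$.
The blow--up limits of such a domain are general Lipschitz epigraphs, in which moving planes or
spheres cannot be started. For H\"older domains the limits include slabs.
Slabs do carry positive solutions, so there is no Liouville theorem to appeal to.

We determine how much regularity is needed. One step is in the spirit of the method of Kondratiev, Liskevich and
Moroz \cite{KLM} for cone--like domains. They use the maximum principle to replace a positive supersolution
by a minimal positive solution of a linear equation, and show that the resulting lower bound is
incompatible with a linear obstruction. No smoothness of the boundary enters.
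Their obstruction is the principal eigenvalue. It applies to all supersolutions, and therefore stops at
an exponent which depends on the cone. We also compare with minimal solutions but use a different
obstruction, the Rellich form associated with translations. This form is monotone and superadditive
on nonnegative sources, so every peak of a solution may be replaced by a minimal solution separately.
The contribution of one peak is estimated from below by the Gaussian isoperimetric inequality.

For an open set $D$ we regard $H^1_0(D)$ as a subspace of $H^1(\R^N)$. Given a ball $B$, we call $u$ a
{\em solution in $(D,B)$} if $0\le u\in H^1_{loc}(B)$,
$$\zeta u\in H^1_0(D)\ \mbox{ for all }\zeta\in C_c^\infty(B),\qquad
-\Delta u=f(u)\ \mbox{ weakly in }D\cap B.$$
Let $\omega$ be a nondecreasing function with $\omega(0+)=0$. An {\em $\omega$--epigraph} is a set which,
in suitable orthonormal coordinates $x=(x',x_N)$, has the form
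$$G=\{x\in\R^N:\:x_N>g(x')\},\qquad |g(x')-g(y')|\le\omega(|x'-y'|).$$
A bounded domain is {\em of class $C^\omega$} if it coincides with an $\omega$--epigraph near each
boundary point. The choices $\omega(r)=Lr$ and $\omega(r)=Lr^\alpha$ give Lipschitz domains and domains of
class $C^\alpha$. Our hypothesis on the boundary is
\begin{equation}\label{half}
\omega(r)=o(\sqrt r)\quad\mbox{as }r\to0.
\end{equation}
All the positive results follow from one local estimate, where $B_\rho=\{|x|<\rho\}$.

\begin{proposition}\label{local}
Let $\omega$ satisfy \eqref{half}. For every $\eps>0$ there is $C=C(\eps,N,f,\omega)$ such that, for every
$\omega$--epigraph $G$ and every solution $u$ in $(G,B_4)$,
$$\int_{B_1}u^{p+1}\,dx\le\eps\int_{B_4}u^{p+1}\,dx+C.$$
\end{proposition}

The first application is a Liouville theorem. In a half--space it is due to Gidas and Spruck \cite{GS2};
see \cite{DSS} and the references there for larger $p$. For epigraphs, Esteban and Lions \cite{EL}
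excluded solutions of finite energy by means of the Rellich identity, and moving planes apply
when $g$ is coercive or bounded from below \cite{EL,BFS}.
We need no condition at infinity on $u$, and none on $g$ beyond the Lipschitz bound.

\begin{theorem}\label{liouville}
Let $G$ be a Lipschitz epigraph. If $0\le u\in C^2(G)\cap C(\overline G)$ satisfies $-\Delta u=u^p$ in $G$
and $u=0$ on $\partial G$, then $u=0$.
\end{theorem}

As a consequence, the blow--up method works in every Lipschitz domain and allows variable coefficients.

\begin{theorem}\label{lipschitz}
Let $\Omega$ be a bounded Lipschitz domain and $a$ a continuous, symmetric, positive definite matrix
on $\overline\Omega$. Let $h\in C(\overline\Omega\times[0,\infty))$ satisfy $s^{-p}h(x,s)\to h_0(x)>0$
uniformly on $\overline\Omega$ as $s\to\infty$. Then the nonnegative solutions $u\in H^1_0(\Omega)$ to
$-\nabla\cdot(a\nabla u)=h(x,u)$ are uniformly bounded.
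\end{theorem}

Our main result locates the threshold of regularity, which lies well below the Lipschitz class and
does not depend on $p$.

\begin{theorem}\label{main}
$(i)$ If $\Omega$ is a bounded domain of class $C^\omega$ and \eqref{half} holds, then \eqref{*} has an
a priori bound. In particular, this is so in every domain of class $C^\alpha$ with $\alpha>\frac12$.

$(ii)$ Let $N\ge3$ and $f(u)=u^p$. There is a bounded domain of class $C^{1/2}$ in which \eqref{*} has
positive solutions $u_j$ with $\|u_j\|_\infty\to\infty$.
\end{theorem}

\begin{remark}
Part $(i)$ involves no cone or capacity density condition, and boundary points may be irregular in the sense
of Wiener. A nonnegative classical solution which vanishes continuously on the boundary is a solution
in our sense, as one sees by testing with $\zeta^2(u-\eps)^+$ and letting $\eps\to0$.
\end{remark}

Section 2 contains the linear tools. In Section 3 we prove Proposition \ref{local}, and in Section 4
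we deduce Theorems \ref{liouville} and \ref{lipschitz}. Section 5 is devoted to Theorem \ref{main}
and ends with some remarks.

\section{Background and auxiliary facts}

We write $\langle\cdot,\cdot\rangle$ for the scalar product in $L^2(\R^N)$, $B(y,r)$ for a ball, and
$e=(0,\dots,0,1)$. The letters $c,C$ stand for positive constants which may change from line to line. Put
$$m=\frac2{p-1},\qquad\beta=2m+2-N.$$
Then $mp=m+2$ and $m(p+1)=N+\beta$, and \eqref{f} gives $\beta>0$.
If $u$ is a solution with nonlinearity $f$, then $r^mu(y+r\,\cdot)$ is a solution in the rescaled sets with
nonlinearity
$$f_r(s)=r^{m+2}f(r^{-m}s).$$
Each $f_r$ satisfies \eqref{f}. On $[0,2^m]$ the functions $f_r$, $r\le1$, are uniformly bounded, and they
converge uniformly to $s^p$ as $r\to0$.

\paragraph{Local properties of solutions.}
The following facts are standard and hold for every open set $D$.

\begin{lemma}\label{basic}
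Let $u$ be a solution in $(D,B)$. Then $-\Delta u\le f(u)$ weakly in $B$, and
\begin{equation}\label{cacc}
\int\zeta^2|\nabla u|^2\le4\int u^2|\nabla\zeta|^2+2\int\zeta^2uf(u)\qquad\mbox{for }\zeta\in C_c^\infty(B).
\end{equation}
Moreover, $u$ is locally bounded in $B$, and its supremum over a ball $B'\Subset B$ is bounded in terms of
$f$, $B$, $B'$ and an upper bound for $\int_Bu^{p+1}$.
\end{lemma}

\begin{proof}
For the first assertion test the equation with $\phi\min\{1,u/\eps\}$, where $0\le\phi\in C_c^\infty(B)$,
drop the nonnegative term containing $|\nabla u|^2$, and let $\eps\to0$.
Testing with $\zeta^2u$ gives \eqref{cacc}.
Finally, $v=1+u$ satisfies $-\Delta v\le Vv$ in $B$ with $V=Cv^{p-1}\in L^q_{loc}$ and
$q=\frac{p+1}{p-1}>\frac N2$. So Moser's estimate \cite[Theorem 4.1]{HL} applies.
\end{proof}

In particular $u\in C^1(D\cap B)$. We always use this representative, with $u=0$ on $B\setminus D$.

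\paragraph{Minimal solutions and the Rellich form.}
For $\varphi\in L^2(\R^N)$ let $R_D\varphi\in H^1_0(D)$ be the solution to $-\Delta v+v=\varphi$ in $D$.
If $\varphi\ge0$, this is the minimal nonnegative solution. The operator $R_D$ is symmetric, and
$\|R_D\varphi\|_{H^1}\le\|\varphi\|_2$. We have
\begin{equation}\label{laplace}
R_D=\int_0^\infty \exp(-t)\,P^D_t\,dt,
\end{equation}
where $P^D_t$ is the Dirichlet heat semigroup. We denote its kernel, extended by zero, by $k^D_t$, and put
$k_t=k_t^{\R^N}$.

Let $D\subset D'$. By the maximum principle $k_t^D\le k_t^{D'}$, so $R_{D'}-R_D$ preserves positivity.
It is also positive semidefinite, because
$\langle\varphi,R_D\varphi\rangle=\max\{2\langle\varphi,v\rangle-\|v\|_{H^1}^2:v\in H^1_0(D)\}$.

For an epigraph $G$ we define the {\em Rellich form}
$$Q(\varphi)=\langle\varphi,\partial_NR_G\varphi\rangle,\qquad\varphi\in L^2(\R^N).$$
If $g$ is smooth, the Rellich identity gives $Q(\varphi)=\frac12\int_{\partial G}|\nabla R_G\varphi|^2dx'$.
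We shall not use this formula. Instead we work with translations, in the spirit of Hadamard's variational formula
and of Savar\'e \cite{Savare}. Put $\varphi_s=\varphi(\cdot-se)$.

\begin{lemma}\label{comparison}
{\sf (Comparison Lemma)}
Let $G$ be the epigraph of a continuous function and $\varphi,\psi\in L^2(\R^N)$. Then
\begin{enumerate}
\item[$(i)$] $\langle\varphi,(R_{G-se}-R_G)\varphi\rangle=2\int_0^sQ(\varphi_t)\,dt$ for $s>0$;
\item[$(ii)$] $0\le Q(\varphi)\le\|\varphi\|_2^2$;
\item[$(iii)$] $Q(\varphi+\psi)\ge Q(\varphi)+Q(\psi)$ if $\varphi,\psi\ge0$.
In particular, $Q(\varphi)\le Q(\psi)$ if $0\le\varphi\le\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma(s)=\langle\varphi,R_{G-se}\varphi\rangle=\langle\varphi_s,R_G\varphi_s\rangle$ and
$v^{(s)}=R_G(\varphi_s+\varphi)$. By symmetry of $R_G$,
$$\gamma(s)-\gamma(0)=\langle\varphi_s-\varphi,v^{(s)}\rangle=\langle\varphi,v^{(s)}(\cdot+se)-v^{(s)}\rangle.$$
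As $s\to0$ we have $v^{(s)}\to2R_G\varphi$ in $H^1(\R^N)$. Hence $\gamma'(0)=2Q(\varphi)$.
Replacing $\varphi$ by $\varphi_t$ we get $\gamma'(t)=2Q(\varphi_t)$, which is continuous in $t$.
This proves $(i)$. By polarization, the symmetric bilinear form of $Q$ is
$$\lim_{s\downarrow0}\frac1{2s}\langle\varphi,(R_{G-se}-R_G)\psi\rangle.$$
Since $G\subset G-se$ for $s>0$, this is nonnegative if $\varphi=\psi$ or if $\varphi,\psi\ge0$.
Together with $\|R_G\varphi\|_{H^1}\le\|\varphi\|_2$, this gives $(ii)$ and $(iii)$.
\end{proof}

\paragraph{Enlargement Lemma.}
We need a quantitative form of the monotonicity of minimal solutions with respect to the domain.
It comes from the isoperimetric inequality of Borell \cite{Borell} and Sudakov and Tsirelson \cite{ST}.
{\em Let $\mathbb P$ be a centered Gaussian measure on a separable Banach space, $\mathcal H_1$ the closed
unit ball of its Cameron--Martin space, and $\Phi$ the standard normal distribution function.
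If $X,X'$ are Borel sets and $X+\eta\mathcal H_1\subset X'$, then}
\begin{equation}\label{borell}
\mathbb P(X')\ge\Phi\big(\Phi^{-1}(\mathbb P(X))+\eta\big).
\end{equation}

\begin{lemma}\label{enlarge}
{\sf (Enlargement Lemma)}
Let $D,D'$ be open sets with $D+\overline B_\eta\subset D'$, where $0<\eta\le1$.
Let $0<t\le2$, $K>1$ and $k_t^D(x,y)\le(1-1/K)\,k_t(x,y)$. Then
$$k_t^{D'}(x,y)\ge(1+c\eta)\,k^D_t(x,y),\qquad c=c(K)>0.$$
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the law of the Brownian bridge from $0$ to $0$ on $[0,t]$, for the generator $\Delta$.
Let $X_D$ be the open set of paths $w$ such that $x+\frac st(y-x)+w(s)\in D$ for all $s\in[0,t]$.
Then $k_t^D(x,y)=k_t(x,y)\,\mathbb P(X_D)$ (see, e.g., \cite{BSimon}).
The set $\mathcal H_1$ consists of the paths $h$ with $h(0)=h(t)=0$ and $\frac12\int_0^t|\dot h|^2\le1$.
They satisfy $\sup|h|\le\frac12\int_0^t|\dot h|\le\sqrt{t/2}\le1$.
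Hence $X_D+\eta\mathcal H_1\subset X_{D'}$.

We may assume that $\mathbb P(X_D)>0$. Then $\mathbb P(X_D)=\Phi(\alpha)$ with
$\alpha\le\alpha_K:=\Phi^{-1}(1-1/K)$. The function $\Phi'/\Phi$ has a lower bound $c>0$ on
$(-\infty,\alpha_K+1]$. So \eqref{borell} gives
$\mathbb P(X_{D'})\ge\Phi(\alpha+\eta)\ge(1+c\eta)\Phi(\alpha)$.
\end{proof}

\section{Proof of Proposition \ref{local}}

In this section $c$ and $C$ depend only on $N$ and $f$.

\paragraph{Normalized solutions.}
Let $K\ge4$ and let $D$ be an open set. We call $U$ a {\em $K$--normalized solution in $D$} if it is a solution
in $(D,B_K)$ with nonlinearity $f_r$ for some $r\le1/K$, and
$$U(0)=1,\qquad U\le2^m\ \mbox{ in }B_K.$$
By Lemma \ref{basic}, $-\Delta U\le C$ in $B_K$. So the mean value of $U$ over $B_\rho$ is at least
$1-C\rho^2$. From this and \eqref{cacc} we obtain, with constants independent of $K$, $D$ and $r$,
\begin{equation}\label{norm}
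\int_{B_1}U^2\ge c,\qquad\int_{B_\rho}|\nabla U|^2\le C(1+\rho)^N\quad\mbox{for }\rho\le K-1.
\end{equation}
The Liouville theorem of Gidas and Spruck \cite{GS1} states that {\em every nonnegative $C^2$ solution to
$-\Delta U=U^p$ in $\R^N$ is zero} for $p$ as in \eqref{f}. (For $N=2$ this holds because nonnegative
superharmonic functions are constant.) It implies that a normalized solution can exist only if the
heat kernel loses a definite proportion to the boundary.

\begin{lemma}\label{visible}
There is $K=K(N,f)\ge4$ such that, if $D$ carries a $K$--normalized solution, then
$$k^D_t(x,y)\le(1-1/K)\,k_t(x,y)\qquad\mbox{for all }x,y\in B_2,\ t\in[1,2].$$
\end{lemma}

\begin{proof}
Otherwise for each $j\ge4$ there are a $j$--normalized solution $U_j$ in some $D_j$, points $x_j,y_j\in B_2$
and $t_j\in[1,2]$ with $k^{D_j}_{t_j}(x_j,y_j)>(1-1/j)k_{t_j}(x_j,y_j)$.
We may assume that $x_j\to x$. Put
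$$\psi_j=k^{D_j}_{1/2}(x_j,\cdot)\in H^1_0(D_j),\qquad\psi=k_{1/2}(x,\cdot).$$
We claim that $\psi_j\to\psi$ in $H^1(\R^N)$. By the semigroup property,
$$\int\big(k_{1/2}(x_j,z)-\psi_j(z)\big)k_{t_j-1/2}(z,y_j)\,dz
\le k_{t_j}(x_j,y_j)-k^{D_j}_{t_j}(x_j,y_j)\to0.$$
Since $0\le\psi_j\le k_{1/2}(x_j,\cdot)$, it follows that $\psi_j\to\psi$ in $L^1_{loc}$, and then in $L^2$.
The function $\theta_j(t)=\|k^{D_j}_{t/2}(x_j,\cdot)\|_2^2$ is convex by the spectral theorem, and
$\theta_j(t)\le\theta(t):=(4\pi t)^{-N/2}$. We have just shown that $\theta_j(1)\to\theta(1)$.
For $0<s<1$,
$$\|\nabla\psi_j\|_2^2=-\theta_j'(1)\le\frac{\theta(1-s)-\theta_j(1)}{s}.$$
Letting $j\to\infty$ and then $s\to0$ we get
$\limsup\|\nabla\psi_j\|_2^2\le-\theta'(1)=\|\nabla\psi\|_2^2$. The claim follows.

By \eqref{norm}, a subsequence of $(U_j)$ converges weakly in $H^1_{loc}(\R^N)$ and strongly in $L^2_{loc}$
to some $U\not\equiv0$ with $0\le U\le2^m$. Let $\phi\in C_c^\infty(\R^N)$.
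For large $j$ the function $(\phi/\psi)\psi_j$ is an admissible test function for $U_j$, and it converges to
$\phi$ in $H^1$. Hence $-\Delta U=U^p$ in all of $\R^N$. By elliptic regularity $U\in C^2$, which contradicts
the Gidas--Spruck theorem.
\end{proof}

We fix this $K$. From now on $G$ is an $\omega$--epigraph, $u$ is a solution in $(G,B_4)$, and
$$r(x)=u(x)^{-1/m}\qquad\mbox{whenever }u(x)>0.$$
Thus the potential $u^{p-1}$ equals $r(x)^{-2}$ at $x$. We call $y$ a {\em peak} if $u(y)>0$,
$B(y,Kr(y))\subset B_2$ and $u\le2^mu(y)$ in $B(y,Kr(y))$.

\paragraph{Minimal solution estimate.}
The next lemma is the only place where \eqref{half} is used.

\begin{lemma}\label{lower}
For every $M\ge1$ there is $r_0=r_0(M,N,f,\omega)\in(0,\frac1{2K}]$ such that every peak $y$ with
$r=r(y)\le r_0$ satisfies
$$Q\big(f(u)\one_{B(y,3r)}\big)\ge cM\,r^{-\beta}.$$
\end{lemma}

\begin{proof}
The function $U=r^mu(y+r\,\cdot)$ is a $K$--normalized solution in the epigraph $D=(G-y)/r$.
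Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and put $V=\chi U\in H^1_0(D)$.
By the spectral theorem, Jensen's inequality and \eqref{norm},
$$\langle V,P^D_tV\rangle\ge\|V\|_2^2\exp\big(-t\|\nabla V\|_2^2/\|V\|_2^2\big)\ge c
\qquad\mbox{for }t\in[1,2].$$
For $\tau,\sigma\in(0,1)$ consider the set
$$A=\{z\in B_2:\:U(z+se)\ge\tau\mbox{ for all }s\in[0,\sigma]\}.$$
If $z\in B_2\setminus A$ and $U(z)\ge2\tau$, then the segment from $z$ to $z+\sigma e$ lies in $D$ and
$\int_0^\sigma|\partial_NU(z+se)|\,ds\ge\tau$. The set of such $z$ has measure at most
$\sigma^2\tau^{-2}\int_{B_3}|\nabla U|^2$. Therefore
$$\|V-V\one_A\|_2\le C(\tau+\sigma/\tau).$$
Recall that $P_t^D$ is a contraction in $L^2$ and that $V\le2^m$. So we can fix $\tau$ and then $\sigma$,
depending only on $N$ and $f$, in such a way that
\begin{equation}\label{mass}
\langle\one_A,P^D_t\one_A\rangle\ge4^{-m}\langle V\one_A,P_t^D(V\one_A)\rangle\ge c\qquad\mbox{for }t\in[1,2].
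\end{equation}

Put $\eta=Mr$. By \eqref{half} we can choose $r_0$ so small that, for $r\le r_0$,
$$\eta\le1,\qquad Mr^2+\omega(Mr^2)\le\sigma r.$$
The second inequality gives $G+\overline B_{\eta r}\subset G-\sigma re$, that is,
$D+\overline B_\eta\subset D-\sigma e$. By Lemmas \ref{visible} and \ref{enlarge},
$$k_t^{D-\sigma e}-k_t^D\ge c\eta\,k^D_t\quad\mbox{on }B_2\times B_2,\qquad t\in[1,2].$$
Let $\varphi=\one_{y+rA}$. Using \eqref{laplace}, scaling and \eqref{mass}, we obtain
\begin{equation}\label{gain}
\langle\varphi,(R_{G-\sigma re}-R_G)\varphi\rangle
\ge r^{N+2}\int_1^2\exp(-r^2t)\,\langle\one_A,(P_t^{D-\sigma e}-P_t^D)\one_A\rangle\,dt\ge c\eta\,r^{N+2}.
\end{equation}

For $0\le s\le\sigma r$ the set $y+rA+se$ lies in $B(y,3r)$, and $u\ge\tau r^{-m}$ on it.
After decreasing $r_0$, \eqref{f} gives $f(u)\one_{B(y,3r)}\ge\frac12\tau^pr^{-m-2}\varphi_s$ for all such $s$.
By Lemma \ref{comparison} $(iii)$, $(i)$ and \eqref{gain},
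$$\sigma r\,Q\big(f(u)\one_{B(y,3r)}\big)\ge c\,r^{-2m-4}\int_0^{\sigma r}Q(\varphi_s)\,ds\ge c\eta\,r^{-\beta}.$$
Since $\eta=Mr$, the lemma follows.
\end{proof}

\paragraph{Covering by peaks.}
Because $p$ is subcritical, the peaks control the whole energy. The first step in the proof is the doubling
argument of Pol\'a\v cik, Quittner and Souplet \cite{PQS}.

\begin{lemma}\label{cover}
Let $0<r_0\le\frac1{2K}$. There is a finite, possibly empty, family of peaks $y_j$ with $r_j=r(y_j)\le r_0$ such
that the balls $B(y_j,3r_j)$ are disjoint and
$$\int_{B_1}u^{p+1}\le Cr_0^{-N-\beta}+C\sum_jr_j^{-\beta}.$$
\end{lemma}

\begin{proof}
Since $u$ is bounded in $B_2$, the function $r$ has a positive lower bound there.
Let $x\in B_1$ and $u(x)\ge r_0^{-m}$. Put $x_0=x$. If $x_i$ is not a peak, choose
$x_{i+1}\in B(x_i,Kr(x_i))$ with $r(x_{i+1})<r(x_i)/2$.
By induction $|x_i-x|+2Kr(x_i)\le2Kr(x)\le1$, so all these balls lie in $B_2$ and the choice is possible.
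The process must stop. Hence there is a peak $y$ with
$$r(y)\le r(x)\le r_0,\qquad|x-y|\le2Kr(x).$$

Now choose $y_1,y_2,\dots$ successively. At step $j$ consider the peaks $y$ with $r(y)\le r_0$ for which
$B(y,3r(y))$ is disjoint from the balls already chosen. Take as $y_j$ one of them for which $r$ is at most twice
its infimum over these peaks. This stops after finitely many steps.
For every peak $y$ with $r(y)\le r_0$, the first chosen ball which meets $B(y,3r(y))$ satisfies
$r_j\le2r(y)$ and $|y-y_j|\le9r(y)$.

Thus for each $x$ as above there is $j$ with $r_j+|x-y_j|\le(2K+11)r(x)$. Consequently
$$u(x)^{p+1}=r(x)^{-N-\beta}\le C\sum_j(r_j+|x-y_j|)^{-N-\beta}.$$
At the remaining points of $B_1$ we have $u^{p+1}\le r_0^{-N-\beta}$. It remains to integrate, using $\beta>0$.
\end{proof}

\paragraph{Proof of Proposition \ref{local}.}
We may assume that $\mathcal E:=1+\int_{B_4}u^{p+1}$ is finite. By \eqref{cacc},
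$\|u\|_{H^1(B_3)}^2\le C\mathcal E$. Fix $0\le\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ on $B_2$, and put
$$\varphi=\zeta f(u),\qquad\psi=\zeta u-2\nabla\zeta\cdot\nabla u-u\Delta\zeta.$$
Then $\varphi,\psi\in L^2$, $\|\psi\|_2^2\le C\mathcal E$ and $\zeta u=R_G(\varphi+\psi)$.
With $F(s)=\int_0^sf$, an integration by parts in $\R^N$ gives
$$Q(\varphi+\psi)=\int\zeta\,\partial_N\zeta\,\big(uf(u)-2F(u)\big)+\int\psi\,\partial_N(\zeta u)\le C\mathcal E.$$
Since $Q$ is a nonnegative quadratic form,
$Q(\varphi)\le2Q(\varphi+\psi)+2Q(\psi)\le C\mathcal E$.

Let $M\ge1$. Take $r_0$ from Lemma \ref{lower} and the peaks $y_j$ from Lemma \ref{cover}.
The balls $B(y_j,3r_j)$ are disjoint and lie in $B_2$. So Lemma \ref{comparison} $(iii)$ yields
$$cM\sum_jr_j^{-\beta}\le\sum_jQ\big(f(u)\one_{B(y_j,3r_j)}\big)\le Q(\varphi)\le C\mathcal E.$$
Hence $\int_{B_1}u^{p+1}\le Cr_0^{-N-\beta}+CM^{-1}\mathcal E$. Choosing $M\ge C/\eps$ completes the proof.
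\qed

\section{Proof of Theorems \ref{liouville} and \ref{lipschitz}}

\paragraph{Proof of Theorem \ref{liouville}.}
Extend $u$ by zero. The equation and the Lipschitz constant of $G$ are invariant under scaling.
So Proposition \ref{local} gives, for all $x\in\R^N$ and $\rho>0$,
\begin{equation}\label{scaled}
\int_{B(x,\rho)}u^{p+1}\le\eps\int_{B(x,4\rho)}u^{p+1}+C_\eps\rho^{-\beta}.
\end{equation}
We absorb the first term on the right as in L.~Simon \cite{LSimon}. For $R>0$ let
$$S=\sup\Big\{\rho^\beta\int_{B(x,\rho)}u^{p+1}:\:B(x,2\rho)\subset B_{2R}\Big\}<\infty.$$
Each such ball $B(x,\rho)$ is covered by $n=n(N)$ balls $B(x_i,\rho/8)$ with $x_i\in B(x,\rho)$, and
$B(x_i,\rho)\subset B_{2R}$. Applying \eqref{scaled} to these balls we get
$S\le n(2^\beta\eps S+8^\beta C_\eps)$. For $\eps=2^{-\beta-1}/n$ this gives $S\le C$, with $C$ independent of $R$.
Thus $\int_{B_R}u^{p+1}\le CR^{-\beta}\to0$ as $R\to\infty$.
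\qed

\paragraph{Proof of Theorem \ref{lipschitz}.}
We follow \cite{GS2}. Solutions are bounded, by the argument of Lemma \ref{basic}.
Since $\Omega$ satisfies a uniform exterior cone condition, they are H\"older continuous in $\overline\Omega$
\cite[Theorems 8.24 and 8.27]{GT}. Suppose that $u_j(x_j)=\max u_j\to\infty$ and $x_j\to x_0$.
Put $r_j=u_j(x_j)^{-1/m}$ and $U_j=r_j^mu_j(x_j+r_j\,\cdot)$, extended by zero.

We have $0\le U_j\le U_j(0)=1$, and the right--hand sides of the rescaled equations are uniformly bounded.
By the same theorems, $(U_j)$ is locally equicontinuous in $\R^N$.
If $x_0\in\partial\Omega$, the rescaled domains are given on ever larger balls by graphs with a fixed Lipschitz
constant. Along a subsequence these graphs tend locally uniformly to $-\infty$ or to a Lipschitz graph.
In all cases we obtain a set $G$, equal to $\R^N$ or to a Lipschitz epigraph, and a continuous $U\ge0$ such that
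$$-\nabla\cdot(a(x_0)\nabla U)=h_0(x_0)U^p\ \mbox{ in }G,\qquad U=0\ \mbox{ outside }G,\qquad U(0)=1.$$
A linear change of variables turns the equation into $-\Delta U=U^p$.
Lipschitz epigraphs are exactly the nonempty proper open sets $G$ such that $G+\mathcal C\subset G$ for some
nonempty open cone $\mathcal C$, so this class is preserved.
We have reached a contradiction with Theorem \ref{liouville} or with the Gidas--Spruck theorem.
\qed

\section{Proof of Theorem \ref{main}}

\paragraph{Proof of $(i)$.}
Cover $\overline\Omega$ by balls $B(x_i,\rho_i)$, $1\le i\le n$, such that $\Omega$ coincides with an
$\omega$--epigraph in $B(x_i,4\rho_i)$. For interior balls a half--space serves as the epigraph.
A fixed rescaling preserves \eqref{f} and \eqref{half}. So Proposition \ref{local} gives, for every nonnegative
solution to \eqref{*},
$$\int_{B(x_i,\rho_i)}u^{p+1}\le\frac1{2n}\int_\Omega u^{p+1}+C.$$
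Summing over $i$ we obtain $\int_\Omega u^{p+1}\le2nC$. Now apply Lemma \ref{basic} with balls
$B\Supset B'\supset\Omega$.
\qed

\medskip
For $(ii)$ we construct rotationally symmetric solutions which concentrate in thin circular grooves.
The problem then becomes two--dimensional, with a weight. We write $(s,z)$ for points of $\R^2$.

\paragraph{The strip.}
Let $\Sigma=\R\times(-1,1)$ and
$$J=\sup\Big\{\int_\Sigma|v|^{p+1}:\:v\in H^1_0(\Sigma),\ \|\nabla v\|_2\le1\Big\}\in(0,\infty).$$
We recall a standard concentration--compactness statement (cf.\ \cite{Lions}).

\begin{lemma}\label{strip}
Let $v_n\in H^1_0(\Sigma)$, $\limsup\|\nabla v_n\|_2\le1$ and $\liminf\int|v_n|^{p+1}\ge J$.
Then, after translations in $s$, a subsequence converges in $H^1$ to a maximizer.
Every maximizer $W\ge0$ satisfies $\int_\Sigma\exp(c|s|)(|\nabla W|^2+W^2)<\infty$ for some $c>0$.
\end{lemma}

\begin{proof}
Summing the Sobolev inequality over the cells $\Sigma_i=(i,i+1)\times(-1,1)$ gives
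$\int|v_n|^{p+1}\le C\sup_i\|v_n\|^{p-1}_{L^{p+1}(\Sigma_i)}$.
So, after translations, a subsequence has a weak limit $v$ with $\theta=\|\nabla v\|_2^2\in(0,1]$.
The Brezis--Lieb lemma \cite{BL} gives $1\le\theta^{(p+1)/2}+(1-\theta)^{(p+1)/2}$.
Hence $\theta=1$ and the convergence is strong.

A maximizer $W\ge0$ solves $-\Delta W=J^{-1}W^p$. By local estimates it is bounded and tends to zero as
$|s|\to\infty$. Test the equation with $\exp(c\min\{|s|,R\})W$ for small $c$, use the Poincar\'e inequality in $z$,
and let $R\to\infty$.
\end{proof}

\paragraph{Solutions in a groove.}
Let $N\ge3$. For $T\ge1$ and small $\delta>0$ put
$$\ell=\delta^{-1/4},\qquad b(s)=1+\frac{\delta s|s|}T,\qquad\mu(s)=(1+\delta s)^{N-2},\qquad
\Pi=\{|s|<\ell,\ |z|<b(s)\}.$$
We call a planar domain $D$ {\em admissible} if
$$D\subset\{\tfrac12<1+\delta s<2,\ |\delta z|<2\},\qquad D\cap\{|s|<\ell,\ |z|<2\}=\Pi.$$
The weight $\mu$ is bounded above and below on $D$ by constants depending only on $N$.
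For $v\in H^1_0(D)$ we have
\begin{equation}\label{sob}
\|v\|_{L^{p+1}(D)}^2\le C\delta^{-\frac4{p+1}}\|\nabla v\|_{L^2(D)}^2,\qquad
\|v\|_{L^2(\Pi')}+\|v\|_{L^{p+1}(\Pi')}\le C\|\nabla v\|_{L^2(\Pi')},
\end{equation}
where $\Pi'$ is the part of $\Pi$ over any subinterval of $(-\ell,\ell)$ of length at least $1$.
The first inequality holds because $|D|\le C\delta^{-2}$. The second holds because $v=0$ for
$|s|<\ell$, $\frac32<|z|<2$.

\begin{proposition}\label{groove}
There exist $T\ge1$ and $\delta_0>0$ such that, for $\delta<\delta_0$ and every admissible $D$, the problem
\begin{equation}\label{weighted}
-\nabla\cdot(\mu\nabla U)=\mu U^p\quad\mbox{in }D,\qquad U\in H^1_0(D),
\end{equation}
has a positive solution with $\sup U\ge1/T$.
\end{proposition}

\begin{proof}
If not, there is a sequence of triples $(T,\delta,D)$ with $T\to\infty$ and $\delta\le\exp(-T)$ for which no such
solution exists. We omit the index and pass to subsequences freely. All constants are independent of the index,
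and all statements are meant for large indices. Put
$$E(v)=\int_D\mu|\nabla v|^2,\qquad I(v)=\int_D\mu|v|^{p+1},\qquad
\kappa=\frac{(N-2)(p-1)}2,\qquad s_*=-\frac{\kappa T}4.$$

{\it Step 1. Freezing the coefficients.}
Let $\xi\in[-\kappa T,0]$. On the strip $\{|z|<b(\xi)\}$ with the constant weight $\mu(\xi)$, the supremum of $I$
under the constraint $E=1$ equals, by scaling,
$$H(\xi)=J\,b(\xi)^2\mu(\xi)^{-\frac{p-1}2}
=J\Big(1-\frac{2\delta\xi^2}T-\kappa\delta\xi\Big)+O(\delta^2T^2).$$
Completing the square, we get
\begin{equation}\label{H}
H(\xi)=H(s_*)-\frac{2J\delta}T(\xi-s_*)^2+O(\delta),\qquad H(s_*)\to J.
\end{equation}

Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$.
We transplant $v\in H^1_0(D)$ to this strip by
$$v^\xi(s,z)=\chi(s/\ell)\,v\big(s,\,zb(s)/b(\xi)\big).$$
Since $|b'(s)|\le2\delta(\kappa+|s-\xi|)$, for $|s|<\ell$ we have
\begin{equation}\label{distortion}
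|b'(s)|+\Big|\frac{b(s)}{b(\xi)}-1\Big|+\Big|\frac{\mu(s)}{\mu(\xi)}-1\Big|
\le C\delta(1+|s-\xi|)^2\le C\delta^{1/2}.
\end{equation}

For $\nu>0$ let $\phi=\nu\min\{|s-\xi|,\ell/4\}$ in $\Pi$ and $\phi=\nu\ell/4$ in $D\setminus\Pi$.
As $|\xi|\le\ell/4$, the function $\phi$ is locally Lipschitz in $D$, and $|\nabla\phi|\le\nu\one_\Pi$.
We say that $v$ is {\em localized at $\xi$} if $E(v\exp\phi)\le C$, with $\nu$ and $C$ independent of the index.
In that case \eqref{sob} gives
\begin{equation}\label{decay}
\int_D\exp(2\phi)|\nabla v|^2+\int_\Pi\exp(2\phi)\big(v^2+|v|^{p+1}\big)\le C,\qquad
\int_{D\setminus\Pi}|v|^{p+1}\le C\delta^{-2}\exp(-\nu\ell/4).
\end{equation}
So the cut--off produces errors smaller than any power of $\delta$, and \eqref{distortion} yields
\begin{equation}\label{transplant}
E(v)=\mu(\xi)\int|\nabla v^\xi|^2+O(\delta),\qquad I(v)=\mu(\xi)\int|v^\xi|^{p+1}+O(\delta).
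\end{equation}
In particular,
\begin{equation}\label{upper}
I(v)\le H(\xi)+C\delta\qquad\mbox{if $v$ is localized at $\xi$ and }E(v)=1.
\end{equation}

Fix a maximizer $W\ge0$ from Lemma \ref{strip}. Let $v_*$ vanish outside $\Pi$ and be equal in $\Pi$ to the
multiple of $\chi(s/\ell)\,W\big((s-s_*)/b(s_*),\,z/b(s)\big)$ for which $E(v_*)=1$.
By the decay of $W$, the function $v_*$ is localized at $s_*$. Its transplant differs from an extremal for $H(s_*)$
by a constant factor and a cut--off only. So \eqref{transplant} gives $I(v_*)\ge H(s_*)-C\delta$.

\smallskip
{\it Step 2. A penalized problem.}
We use a penalization of the kind introduced in \cite{dPF,BW}. Let $I_0,I_1,I_2$ be the parts of the integral $I$ over
$$D_0=\Pi\cap\{|s-s_*|<\kappa T/8\},\qquad D_1=\Pi\setminus D_0,\qquad D_2=D\setminus\Pi.$$
Fix $\gamma\in C^1[0,\infty)$ with $0\le\gamma'\le1$, $\gamma(t)=t$ for $t\le1$ and $\gamma'(t)=0$ for $t\ge2$. Put
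$$\Psi=I_0+\eps_1\gamma(I_1/\eps_1)+\eps_2\gamma(I_2/\eps_2),\qquad\eps_1=1/T,\quad\eps_2=\delta^{5/(p-1)}.$$
Then $\Psi\le I$ and $\Psi\le I_0+2\eps_1+2\eps_2$. By \eqref{decay},
\begin{equation}\label{inactive}
I_1(v)<\eps_1,\quad I_2(v)<\eps_2\qquad\mbox{if $v$ is localized at $\xi$ and }|\xi-s_*|\le\kappa T/16.
\end{equation}

The embedding $H^1_0(D)\subset L^{p+1}(D)$ is compact, so $\Psi$ has a maximizer $u\ge0$ on $\{E\le1\}$.
By \eqref{inactive},
\begin{equation}\label{test}
\Psi(u)\ge\Psi(v_*)=I(v_*)\ge H(s_*)-C\delta.
\end{equation}
Hence $I_0(u)\ge J-o(1)$. In particular $t\mapsto\Psi(tu)$ is strictly increasing for $t>0$, so $E(u)=1$.
The Euler--Lagrange equation is
\begin{equation}\label{EL}
-\nabla\cdot(\mu\nabla u)=\lambda\mu q\,u^p\quad\mbox{in }D,
\end{equation}
where $q=1$ on $D_0$ and $q=\gamma'(I_i(u)/\eps_i)\in[0,1]$ on $D_i$, $i=1,2$.
Testing with $u$ shows that $0<\lambda\le1/I_0(u)\le C$.

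\smallskip
{\it Step 3. The maximizer is localized.}
By \eqref{sob} and \eqref{distortion}, the transplants $u^0\in H^1_0(\Sigma)$ satisfy the assumptions of
Lemma \ref{strip}. So there are numbers $\xi$ such that $u^0(\cdot+\xi,\cdot)$ converges in $H^1$ to a maximizer.
Since $I_0(u)\ge J/2$, the point $\xi$ stays within a bounded distance of the interval $|s-s_*|<\kappa T/8$.
Hence $\xi\in[-\kappa T,0]$.

Let $\eps>0$. By the strong convergence there is $R$, independent of the index, such that the part of $E(u)$ over
$\Pi\cap\{|s-\xi|<R\}$ is at least $1-\eps$. By \eqref{sob}, the $L^{p+1}$ norm of $u$ over the rest of $\Pi$ is then
at most $C\sqrt\eps$. Test \eqref{EL} with $u\exp(2\phi)$. For $w=u\exp\phi$ we obtain
$$E(w)=\int_\Pi\mu|\nabla\phi|^2w^2+\lambda\int_D\mu q\,u^{p-1}w^2.$$
The first term is at most $C\nu^2E(w)$. We split the second term into three parts and use H\"older's inequality
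and \eqref{sob}. The part over $\Pi\cap\{|s-\xi|<R\}$ is at most $C\exp(2\nu R)$.
The part over the rest of $\Pi$ is at most $C\eps^{(p-1)/2}E(w)$.
The part over $D_2$ vanishes if $I_2(u)\ge2\eps_2$, and otherwise it is at most
$$C\eps_2^{\frac{p-1}{p+1}}\delta^{-\frac4{p+1}}E(w)=C\delta^{\frac1{p+1}}E(w).$$
Fixing $\nu$ and $\eps$ small, we conclude that $E(w)\le C$. Thus $u$ is localized at $\xi$.

\smallskip
{\it Step 4. The penalization is inactive.}
By \eqref{test} and \eqref{upper}, $H(s_*)-C\delta\le I(u)\le H(\xi)+C\delta$.
So \eqref{H} gives $|\xi-s_*|\le C\sqrt T\le\kappa T/16$. By \eqref{inactive}, $q\equiv1$.
Therefore $U=\lambda^{1/(p-1)}u$ solves \eqref{weighted}, and it is positive by the strong maximum principle.
Moreover $\lambda=1/I(u)\to1/J$ and
$$J/2\le I_0(u)\le C(\sup u)^{p-1}\int_\Pi u^2\le C(\sup u)^{p-1}.$$
Hence $\sup U\ge c\ge1/T$, contrary to the choice of the sequence.
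\end{proof}

\paragraph{Proof of $(ii)$.}
Fix $T$ and $\delta_0$ as in Proposition \ref{groove}. For $\delta>0$ define
$$g_\delta(t)=\begin{cases}
\operatorname{sign}(|t|-\delta)\sqrt{T\,\big||t|-\delta\big|},&|t|\le2\delta,\\[2pt]
\sqrt{T\,(3\delta-|t|)^+},&|t|\ge2\delta.
\end{cases}$$
The $C^{1/2}$ seminorm of $g_\delta$ is at most $C\sqrt T$, independently of $\delta$.
Let $t_j=2^{-j-1}$, $j\ge1$. Choose $\delta_j<\delta_0$ so small that $T\delta_j<\frac14$ and the intervals
$|t-t_j|\le3\delta_j$ are disjoint subsets of $(0,\frac12)$. Put
$$g(t)=1+\sum_{j}g_{\delta_j}(t-t_j),\qquad\Omega=\{x\in\R^N:\:g(x_N)<|x'|<2,\ |x_N|<1\}.$$
The summands have disjoint supports, so $g\in C^{1/2}(\R)$ and $\frac12<g<\frac32$.
The set $\Omega$ is connected, since $N\ge3$.
Near a point of the inner boundary with $|x_N|<1$ it is given, after a rotation in $x'$, by
$$x_1>\big(g(x_N)^2-x_2^2-\dots-x_{N-1}^2\big)^{1/2}.$$
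Near all other boundary points it is Lipschitz. Thus $\Omega$ is of class $C^{1/2}$.

Fix $j$ and introduce the variables $s=(|x'|-1)/\delta_j$, $z=(x_N-t_j)/\delta_j$.
For $|z|<2$ the inequality $|x'|>g(x_N)$ is equivalent to $|z|<1+\delta_js|s|/T$.
So the meridian section of $\Omega$ becomes an admissible domain with $\delta=\delta_j$.
Let $U_j$ be the solution given by Proposition \ref{groove}. Since $\mu=|x'|^{N-2}$, the function
$u_j(x)=\delta_j^{-m}U_j(s,z)$ is a positive solution to \eqref{*}. It satisfies
$\|u_j\|_\infty\ge\delta_j^{-m}/T\to\infty$.
\qed

\paragraph{Concluding remarks.}
Informally, both parts of Theorem \ref{main} reflect the same balance.
In a domain of class $C^\alpha$, moving a peak of width $r$ inwards by a distance $r$ gives it extra room of order
$r^{1/\alpha}$ in every direction. This changes its energy by a relative amount of order at least $r^{1/\alpha-1}$.
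The tension of a ring of unit radius, or the cut--off in the Rellich identity, accounts for a relative change of
order $r$. The two effects are comparable exactly when $\alpha=\frac12$.

The example uses a ring and therefore needs $N\ge3$. We do not know whether \eqref{half} can be weakened for the
autonomous problem \eqref{*} in the plane.

\begin{small}
\begin{thebibliography}{99}

\bibitem{BFS} N. Beuvin, A. Farina and B. Sciunzi,
Monotonicity for solutions to semilinear problems in epigraphs, arXiv preprint, 2025.

\bibitem{Borell} C. Borell, The Brunn--Minkowski inequality in Gauss space,
{\em Invent. Math.} {\bf 30} (1975), 207--216.

\bibitem{BL} H. Brezis and E. Lieb, A relation between pointwise convergence of functions and convergence of
functionals, {\em Proc. Amer. Math. Soc.} {\bf 88} (1983), 486--490.

\bibitem{BT} H. Brezis and R. E. L. Turner, On a class of superlinear elliptic problems,
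{\em Comm. Partial Differential Equations} {\bf 2} (1977), 601--614.

\bibitem{BW} J. Byeon and Z.-Q. Wang, Standing waves with a critical frequency for nonlinear Schr\"odinger
equations, II, {\em Calc. Var. Partial Differential Equations} {\bf 18} (2003), 207--219.

\bibitem{DQ} W. Dai and G. Qin, Method of scaling spheres: Liouville theorems in inner or outer generalized radially
convex domains, blowing--up analysis on domains with not necessarily $C^1$--smooth boundary and other applications,
arXiv preprint, 2023.

\bibitem{Dancer} E. N. Dancer, The effect of domain shape on the number of positive solutions of certain nonlinear
equations, {\em J. Differential Equations} {\bf 74} (1988), 120--156.

\bibitem{FLN} D. G. de Figueiredo, P.-L. Lions and R. D. Nussbaum, A priori estimates and existence of positive
solutions of semilinear elliptic equations, {\em J. Math. Pures Appl.} {\bf 61} (1982), 41--63.

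\bibitem{dPF} M. del Pino and P. Felmer, Local mountain passes for semilinear elliptic problems in unbounded domains,
{\em Calc. Var. Partial Differential Equations} {\bf 4} (1996), 121--137.

\bibitem{DSS} L. Dupaigne, B. Sirakov and Ph. Souplet, A Liouville--type theorem for the Lane--Emden equation in a
half--space, {\em Int. Math. Res. Not.} (2022); arXiv:2003.11466.

\bibitem{EL} M. J. Esteban and P.-L. Lions, Existence and non--existence results for semilinear elliptic problems in
unbounded domains, {\em Proc. Roy. Soc. Edinburgh Sect. A} {\bf 93} (1982), 1--14.

\bibitem{GS1} B. Gidas and J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations,
{\em Comm. Pure Appl. Math.} {\bf 34} (1981), 525--598.

\bibitem{GS2} B. Gidas and J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations,
{\em Comm. Partial Differential Equations} {\bf 6} (1981), 883--901.

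\bibitem{GT} D. Gilbarg and N. S. Trudinger, {\em Elliptic Partial Differential Equations of Second Order},
2nd ed., Springer, 1983.

\bibitem{HL} Q. Han and F. Lin, {\em Elliptic Partial Differential Equations}, 2nd ed., Amer. Math. Soc., 2011.

\bibitem{KLM} V. Kondratiev, V. Liskevich and V. Moroz, Positive solutions to superlinear second--order divergence type
elliptic equations in cone--like domains, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 22} (2005), 25--43.

\bibitem{Lions} P.-L. Lions, The concentration--compactness principle in the calculus of variations. The locally
compact case, part 2, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 1} (1984), 223--283.

\bibitem{MR} P. J. McKenna and W. Reichel, A priori bounds for semilinear equations and a new class of critical
exponents for Lipschitz domains, {\em J. Funct. Anal.} {\bf 244} (2007), 220--246.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via
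Liouville--type theorems, I, {\em Duke Math. J.} {\bf 139} (2007), 555--579.

\bibitem{Savare} G. Savar\'e, Regularity results for elliptic equations in Lipschitz domains,
{\em J. Funct. Anal.} {\bf 152} (1998), 176--201.

\bibitem{BSimon} B. Simon, {\em Functional Integration and Quantum Physics}, Academic Press, 1979.

\bibitem{LSimon} L. Simon, Schauder estimates by scaling,
{\em Calc. Var. Partial Differential Equations} {\bf 5} (1997), 391--407.

\bibitem{ST} V. N. Sudakov and B. S. Tsirelson, Extremal properties of half--spaces for spherically invariant measures,
{\em J. Soviet Math.} {\bf 9} (1978), 9--18.

\end{thebibliography}
\end{small}

\end{document}
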